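\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}

\newcommand{\mypar}[1]{\smallskip\noindent\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\OT}{\mathrm{OT}}
\newcommand{\side}{\mathrm{side}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\mm}{\mathbf{m}}

\title{Cyclic Polytopes in Spatial Point Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many points in general position in $\RR^3$ are needed to guarantee $n$ points whose convex hull is combinatorially a cyclic polytope. The previous upper bound, $2^{2^{O(n)}}$, comes from finding a subsequence in which all quadruples have the same orientation, and it is tight for that stronger requirement. We show that for cyclic polytopes the answer is $2^{\Theta(n^2\log n)}$. First, we construct sets of $2^{\Omega(n^2\log n)}$ points, even in convex position, that span no cyclic polytope with $n$ vertices. Second, we prove that no such set has more than $2^{O(n^2\log n)}$ points.
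\end{abstract}

\section{Introduction}\label{sec:intro}

How many points in space force a convex polytope of a prescribed combinatorial type? In the plane there is just one type for each number of vertices, and this is the question of Erd\H{o}s and Szekeres~\cite{ES35}. In $\RR^d$, the only type that can be forced is the cyclic polytope, because every set of points on the moment curve $(t,t^2,\ldots,t^d)$ spans one. It is a classical consequence of Ramsey's theorem that this type is indeed forced; see Gr\"unbaum~\cite{Gr03} and Cordovil and Duchet~\cite{CD00}. Let $\cp_d(n)$ be the least $N$ such that every set of $N$ points in general position in $\RR^d$ contains the vertex set of a polytope combinatorially equivalent to the cyclic $d$-polytope with $n$ vertices.

When $d$ is even, $\cp_d(n)$ is known to grow as an exponential tower of height $d$. The argument for the lower bound fails when $d$ is odd. For $d=3$, the best bounds we are aware of are $2^{\Omega(\sqrt n)}\le \cp_3(n)\le 2^{2^{O(n)}}$.

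\mypar{Our results.}
We settle the three-dimensional case by proving\footnote{Logarithms are taken to base 2.}
\[
\cp_3(n)=2^{\Theta(n^2\log n)}.
\]
Equivalently, every set of $N$ points in general position in $\RR^3$ spans a cyclic polytope with $\Omega(\sqrt{\log N/\log\log N})$ vertices, and this is tight up to a constant factor. We first give the construction for the lower bound, and reduce the upper bound to point sets in convex position (Section~\ref{sec:bounds}). Next, we prove the upper bound for such sets (Section~\ref{sec:convex}). We end with open problems (Section~\ref{sec:con}).

\mypar{Related work.}
A point sequence in $\RR^d$ is \emph{order-type homogeneous} if all its $(d+1)$-tuples have the same orientation. Let $\OT_d(n)$ be the least length of a sequence in general position that guarantees such a subsequence with $n$ terms. Homogeneous sequences span cyclic polytopes, so $\cp_d(n)\le\OT_d(n)$. Improving on Conlon et al.~\cite{CFPSS14}, Suk~\cite{Suk14} bounded $\OT_d(n)$ by a tower of height $d$ with $O(n)$ on top. Matching lower bounds are due to Eli\'a\v{s} and Matou\v{s}ek~\cite{EM13} for $d=3$, and to B\'ar\'any, Matou\v{s}ek, and P\'or~\cite{BMP16}, building on~\cite{EMRS14}, in general. In particular, $\OT_3(n)=2^{2^{\Theta(n)}}$. Chen and Pohoata~\cite{CP26} recently showed that the growth remains doubly exponential for sequences that project to a convex polygon.

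For even $d$, the vertices of every cyclic polytope can be arranged in a homogeneous sequence~\cite{St87,CD00}. Passing to a monotone subsequence gives $\OT_d(n)\le\cp_d(n^2)$, so the two functions have the same tower height. Our result shows that they differ by a full exponential for $d=3$.

If any convex polytope with $n$ vertices will do, then fewer points suffice in $\RR^3$. Pohoata and Zakharov~\cite{PZ22} proved an upper bound of $2^{o(n)}$, and Shao~\cite{Sh26} improved it to $2^{O(n^{32/33}\log n)}$. K\'arolyi and Valtr~\cite{KV03} proved a lower bound of $2^{\Omega(\sqrt n)}$, which is the lower bound on $\cp_3(n)$ quoted above. See~\cite{MS00} for a survey of earlier results.

\mypar{Definitions.}
A finite set $X\subset\RR^3$ is in \emph{general position} if no four of its points are coplanar, and in \emph{convex position} if every point is a vertex of $\conv(X)$. Two vertices of a polytope are \emph{neighbors} if they span an edge. The neighbors of a vertex of a simplicial 3-polytope form a cycle, its \emph{link}. A simplicial 3-polytope with $n$ vertices has $3n-6$ edges, and its graph determines its combinatorial type.

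The graph of the cyclic 3-polytope with $n$ vertices consists of a path on $n-2$ vertices and two \emph{apexes}, which are adjacent to each other and to all other vertices. A set is \emph{cyclic} if it is the vertex set of a polytope with this graph. We say that $X$ is \emph{$n$-free} if it is in general position and has no cyclic subset of size $n$. We assume $n\ge5$ throughout.

\mypar{Initial observations.}
To find a cyclic subset, it is enough to find two vertices with many common neighbors.

\begin{lemma}\label{lem:common}
If $X$ is $n$-free and $S\subseteq X$, then any two vertices of $\conv(S)$ have fewer than $2n$ common neighbors.
\end{lemma}
\begin{proof}
Suppose that $u$ and $v$ have $2n$ common neighbors. Take a plane through $u$ and $v$ that contains no other point of $S$, and a set $Y$ of $n-2$ common neighbors on one side of it. In $\conv(Y\cup\{u,v\})$, the points $u$ and $v$ are adjacent to each other and to all of $Y$. The link of $u$ contains a path through $Y$. This accounts for $1+2(n-2)+(n-3)=3n-6$ edges, that is, for all of them. Hence $Y\cup\{u,v\}$ is cyclic, a contradiction.
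\end{proof}

\begin{lemma}\label{lem:facet}
Let $U$ and $S$ be disjoint sets such that $U\cup S$ is $n$-free and in convex position, $|U|\ge2$, and $|S|\ge n|U|^2$. Then some plane through three points of $S$ has all of $U$ on one side.
\end{lemma}
\begin{proof}
Otherwise every facet of $\conv(U\cup S)$ has a vertex in $U$. For $y\in S$, every edge of the link of $y$ then has an endpoint in $U$, so $y$ has at least two neighbors in $U$. Some two points of $U$ have at least $|S|/\binom{|U|}{2}\ge2n$ common neighbors, contrary to Lemma~\ref{lem:common}.
\end{proof}

\begin{lemma}\label{lem:separate}
In a cyclic set in general position with apexes $u$ and $v$, the plane through any three other points separates $u$ from $v$.
\end{lemma}
\begin{proof}
The convex hull of these five points has nine edges, seven of which are incident to $u$ or $v$. So the three other points do not span a facet of it.
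\end{proof}

\section{Extremal bounds for cyclic polytopes in space}\label{sec:bounds}

Our main result is the following.

\begin{theorem}\label{thm:main}
There are constants $c_1,c_2>0$ such that $n^{c_1n^2}\le\cp_3(n)\le n^{c_2n^2}$ for all sufficiently large $n$. The lower bound is attained by sets in convex position.
\end{theorem}

\subsection{The lower bound}\label{ssec:lower}

We index the points by strings of digits, so that the slope of a pair is governed by the leading digit in which the two strings differ. De Carufel et al.~\cite[Section~2.2]{DCD18} use this device to bound convex chains in Cartesian products, and it also underlies the geometric stepping-up construction in~\cite{EMRS14}. We use a large alphabet, which is the source of the factor $\log n$ in the exponent.

\begin{lemma}\label{lem:lower}
For all integers $m,r\ge2$, there is a set of $r^{m^2}$ points in general and convex position in $\RR^3$ whose cyclic subsets have at most $6m+18r^2+2$ points.
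\end{lemma}
\begin{proof}
Let $M=m^2$. Let $\tau$ be the permutation of $1,\ldots,M$ obtained by reversing each of the $m$ consecutive blocks of length $m$, and put $g_i=-2^{-\tau(i)}$. Then:
\begin{enumerate}
\item[(G1)] every monotone subsequence of $g_1,\ldots,g_M$ has at most $m$ terms;
\item[(G2)] there are no indices $i<j<k$ with $g_j<g_k<g_i$;
\item[(G3)] if $g_i<g_j<g_k$, then $g_k-g_j<g_j-g_i$.
\end{enumerate}
Let $\varepsilon>0$ be small, and put $\varepsilon_i=\varepsilon^{3^i}$. Asymptotic notation in this proof refers to $\varepsilon\to0$, with $m$ and $r$ fixed. We identify a string $x\in\{0,\ldots,r-1\}^M$ with the point $(t_x,t_x^2,f_x)$, where
\[
t_x=\sum_{i=1}^M x_i\varepsilon_i,\qquad f_x=\sum_{i=1}^M x_ig_i\varepsilon_i .
\]
The order by $t$ is the lexicographic order. Let $\delta(x,y)$ be the first index at which $x$ and $y$ differ. If $\delta(x,y)=i$, then $|t_y-t_x|=\Theta(\varepsilon_i)$, and the slope $s(x,y)=(f_y-f_x)/(t_y-t_x)$ equals $g_i+O(\varepsilon_i^2)$.

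For a triple $T=\{x,y,z\}$, let $[T]=[x,y,z]=(s(y,z)-s(x,y))/(t_z-t_x)$. This second divided difference is symmetric in its arguments. The \emph{index} of $T$ is the first position $i$ at which the three strings are not all equal. If their $i$-th digits are distinct, we call $T$ \emph{flat}, and we have $[T]=O(\varepsilon_i)=o(1)$. Otherwise we may name the strings so that $\delta(x,y)=\delta(x,z)=i<j=\delta(y,z)$, and then
\begin{equation}\label{eq:dd}
[T]=\frac{g_j-g_i+o(1)}{t_y-t_x},\qquad\text{so}\qquad |[T]|=\Theta(1/\varepsilon_i).
\end{equation}

The plane through $T$ is the graph of the quadratic polynomial $Q$ that interpolates $f$ on $T$. For another string $u$ and any two strings $y,y'\in T$, Newton's formula gives
\[
f_u-Q(t_u)=\big([u,y,y']-[T]\big)(t_u-t_y)(t_u-t_{y'}).
\]
Hence, if $u$ precedes or follows all of $T$, then the side of the plane that contains $u$ is
\[
\side(u,T)=\sgn\big([u,y,y']-[T]\big).
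\]
In particular, \eqref{eq:dd} yields
\begin{equation}\label{eq:far}
\side(u,T)=-\sgn[T]\quad\text{if $T$ is not flat and $\delta(u,y)$ is less than the index of $T$.}
\end{equation}

\begin{claim}\label{cl:lower}
Let $u\ne v$ be strings, and let $Y$ be a set of other strings such that each of $u$ and $v$ precedes or follows all of $Y$. Call $T\subseteq Y$ \emph{bad} if $\side(u,T)=\side(v,T)\ne0$. If $Y$ has no bad triple, then $|Y|\le2m+6r^2$.
\end{claim}

Let $k=\delta(u,v)$. The \emph{level} of $y\in Y$ is $\max\{\delta(y,u),\delta(y,v)\}$. Partition $Y$ into
\[
Y_u=\{y:\delta(y,u)>k\},\qquad Y_v=\{y:\delta(y,v)>k\},\qquad Y_0=\{y:\delta(y,u)=\delta(y,v)\le k\}.
\]
Among any $r+1$ strings, some triple is not flat. If they all have level $\ell$ and share their first $\ell$ digits, then this triple is bad by~\eqref{eq:far}. Consequently, each of the three parts has at most $r^2$ strings of any one level.

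Suppose that $T=\{x,y,z\}\subseteq Y_0$ has levels $a<b<c$. By~\eqref{eq:dd}, both $[u,y,z]$ and $[v,y,z]$ are of the form $(g_c-g_b+o(1))/(t_z-t_y)$, and they dominate $[T]$. So $T$ is bad. It follows that $|Y_0|\le2r^2$.

Next consider $Y_u$. Replacing every digit $x_i$ by $r-1-x_i$ is an affine symmetry of the point set, so we may assume that $u$ follows $Y$. Then strings of $Y_u$ with a larger level have a larger value of $t$. By~\eqref{eq:far}, every non-flat triple $T\subseteq Y_u$ has $\side(v,T)=-\sgn[T]$. Therefore
\begin{equation}\label{eq:need}
\side(u,T)\ne-\sgn[T]\quad\text{for every non-flat triple $T\subseteq Y_u$.}
\end{equation}
If $T=\{x,y,z\}\subseteq Y_u$ has levels $a<b<c$, then $[T]$ has the sign of $g_b-g_a$, while $[u,y,z]$ has the sign of $g_c-g_b$ and dominates $[T]$. By~\eqref{eq:need}, these signs agree. So $g$ is monotone on the levels of $Y_u$, and by (G1) there are at most $m$ levels.

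We show that every level $b$ of $Y_u$, other than the smallest level $a$ and the largest level $c$, has only one string. Suppose that $y\ne y'$ both have level $b$, and let $j=\delta(y,y')\ge b$. Take $x,z\in Y_u$ of levels $a$ and $c$, respectively, and put $T=\{x,y,y'\}$. If $j=b$, then $\{u,y,y'\}$ is flat and $T$ is not, so $\side(u,T)=-\sgn[T]$, contrary to~\eqref{eq:need}. Hence $j>b$. Now $[T]$ has the sign of $g_j-g_a$, while $[u,y,y']$ has the sign of $g_b-g_j$ and dominates $[T]$. By~\eqref{eq:need}, the value $g_j$ lies between $g_a$ and $g_b$. From (G2) and the monotonicity just proved, we obtain $g_a<g_j<g_b<g_c$. Finally, let $T'=\{y,y',z\}$. By~\eqref{eq:dd} and (G3),
\[
[T']=\frac{g_b-g_j+o(1)}{t_z-t_y}>\frac{g_c-g_b+o(1)}{t_z-t_y}=[u,y,z]
\]
and $[T']>0$. So $T'$ violates~\eqref{eq:need}. We conclude that $|Y_u|\le m+2r^2$. The same bound holds for $Y_v$, and Claim~\ref{cl:lower} follows.

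Now fix a sufficiently small $\varepsilon$, and perturb the third coordinates slightly to achieve general position. The points still project to a parabola, so they are in convex position, and every bad triple remains bad. Consider a cyclic subset with apexes $u$ and $v$. The values $t_u$ and $t_v$ divide its other points into three groups. By Lemma~\ref{lem:separate}, no group has a bad triple, so each has at most $2m+6r^2$ points.
\end{proof}

For large $n$, take $m=\lfloor n/12\rfloor-1$ and $r=\lfloor\sqrt n/6\rfloor$. Then $6m+18r^2+2<n$ and $r^{m^2}=n^{\Omega(n^2)}$. This proves the lower bound in Theorem~\ref{thm:main}.

\subsection{The upper bound for interior points}\label{ssec:interior}

The next lemma combines two known labeling arguments for monotone paths: that of Seidenberg~\cite{Sei59} for pairs, and that of Moshkovitz and Shapira~\cite{MSh14} for triples (see also~\cite{FPSS12}).

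\begin{lemma}\label{lem:interior}
If $X$ is $n$-free, then every tetrahedron with vertices in $X$ has at most $(2n+1)^{16n^2}$ points of $X$ in its interior.
\end{lemma}
\begin{proof}
Put $F=(2n+1)^{4n^2}$, and suppose that the tetrahedron $u_0u_1u_2u_3$ has more than $F^4$ interior points. Order them arbitrarily, and let $\beta_0,\ldots,\beta_3$ be the barycentric coordinates. Color a pair $y<y'$ by the index $i$ that minimizes $\beta_i(y')/\beta_i(y)$; there are no ties, by general position. Label each point by the numbers of vertices in the longest increasing paths of the four colors that end there. The labels are distinct, so some monochromatic increasing path $P$ has more than $F$ vertices. Assume that its color is $0$. Then the functions $\xi_j=\beta_j/\beta_0$, for $j=1,2,3$, strictly increase along $P$.

Color a triple $y<y'<y''$ in $P$ by the index $j$ that minimizes $(\xi_j(y'')-\xi_j(y'))/(\xi_j(y')-\xi_j(y))$; again there are no ties. We claim that there are points $y_1<\dots<y_{2n}$ in $P$ whose consecutive triples all have the same color. If not, label each pair by the vector in $\{1,\ldots,2n\}^3$ that records, for each color, the largest number of points in such a sequence ending with this pair. Assign to a point $y$ the down-set generated by the labels of the pairs $x<y$. For $y<y'$, the label of $(y,y')$ lies in the down-set of $y'$ but not in that of $y$. So the down-sets are distinct. This is impossible, as there are at most $F$ of them.

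Assume that the common color is $1$. Then, on $y_1,\ldots,y_{2n}$, both $\xi_2$ and $\xi_3$ are strictly convex functions of $\xi_1$. For each $i$, there are thus reals $\alpha$ and $\gamma$ such that the affine function $\beta_2-\alpha\beta_1-\gamma\beta_0$ vanishes at $y_i$ and is positive at the other $y_j$. It also vanishes at $u_3$ and is positive at $u_2$. Hence $y_iu_3$ is an edge of $\conv\{u_2,u_3,y_1,\ldots,y_{2n}\}$, and so is $y_iu_2$ by symmetry. This contradicts Lemma~\ref{lem:common}.
\end{proof}

If $\conv(X)$ has $h$ vertices, then joining one vertex to the facets that do not contain it covers $X$ by at most $2h$ tetrahedra; this count is also used in~\cite{Sh26}. Consequently, every $n$-free set satisfies
\begin{equation}\label{eq:reduce}
|X|\le h\big(1+2(2n+1)^{16n^2}\big).
\end{equation}
It remains to bound $h$.

\section{The upper bound in convex position}\label{sec:convex}

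\begin{lemma}\label{lem:convex}
Every $n$-free set in convex position has at most $n^{O(n^2)}$ points.
\end{lemma}

We begin with an outline of the proof. We define \emph{chains}, which are cyclic sets of a special form and must therefore be short. We then shrink the point set repeatedly, while collecting \emph{gates}. A gate is a pair of points, one on each side of the remaining set, such that every remaining pair continues a chain through one of the two. It is labeled by the lengths of these two chains. Labels do not repeat, so there are only $O(n^2)$ gates. The remaining pairs are covered by \emph{classes}, according to the chains that they continue, and only $O(n^2)$ classes ever arise. By Lemma~\ref{lem:facet}, a class that produces no new gate cannot contain long increasing sequences of subsets. A weighted Erd\H{o}s--Szekeres argument then shows that we can shrink the set only $O(n^2)$ times. Each step costs a factor of $n^{O(1)}$.

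For the rest of this section, $n\ge256$ and $X$ is an $n$-free set in convex position.

\subsection{Chains}\label{ssec:chains}

We first send one edge to infinity. Let $u_0v_0$ be an edge of $\conv(X)$, and let $X'=X\setminus\{u_0,v_0\}$. Choose a basis $\varphi_0,\ldots,\varphi_3$ of the affine functions on $\RR^3$ such that $\varphi_0>0$ on $X'$, and $(\varphi_0,\ldots,\varphi_3)$ equals $(0,0,1,0)$ at $u_0$ and $(0,0,0,1)$ at $v_0$. On $X'$, define
\[
t=\varphi_1/\varphi_0,\qquad f_0=\varphi_2/\varphi_0,\qquad f_1=\varphi_3/\varphi_0,\qquad f_\lambda=(1-\lambda)f_0+\lambda f_1 .
\]
The affine function $\sum_i c_i\varphi_i$ has the sign of $c_0+c_1t+c_2f_0+c_3f_1$ on $X'$, the sign of $c_2$ at $u_0$, and the sign of $c_3$ at $v_0$. So the planes that have $u_0$ and $v_0$ strictly on the same side are exactly those with an equation $f_\lambda=\alpha t+\gamma$, where $0<\lambda<1$. That side is given by $f_\lambda>\alpha t+\gamma$.

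By general position, the values of $t$ are distinct. We order $X'$ by $t$, and we always list pairs and triples in increasing order. The \emph{$\lambda$-view} is the planar point set $\{(t(w),f_\lambda(w)):w\in X'\}$. Let $\sigma_{yy'}(\lambda)$ be the slope of the pair $(y,y')$ in this view; it is an affine function of $\lambda$. Since every $w\in X'$ is a vertex of $\conv(X)$, we can fix $\lambda_w\in(0,1)$ and $\alpha_w\in\RR$ such that
\begin{equation}\label{eq:tangent}
\sigma_{xw}(\lambda_w)<\alpha_w\ \text{ for all }x<w,\qquad \sigma_{wx'}(\lambda_w)>\alpha_w\ \text{ for all }x'>w.
\end{equation}

For a triple $T=(x,w,x')$, put $D_T(\lambda)=\sigma_{wx'}(\lambda)-\sigma_{xw}(\lambda)$. This affine function is positive exactly when $w$ lies below the segment $xx'$ in the $\lambda$-view. In particular, $D_T(\lambda_w)>0$. We call $T$ \emph{active} if $D_T$ has a root $\rho(T)\in(0,1)$; equivalently, if the plane through $T$ has $u_0$ and $v_0$ on the same side. An active triple has
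\begin{itemize}
\item \emph{type} $+$ and \emph{height} $\rho(T)$ if $D_T$ is decreasing, that is, if $\rho(T)>\lambda_w$;
\item \emph{type} $-$ and \emph{height} $1-\rho(T)$ if $D_T$ is increasing, that is, if $\rho(T)<\lambda_w$.
\end{itemize}
We use two symmetries. Exchanging $f_0$ and $f_1$ switches the types and preserves the heights. Replacing $t$ by $-t$ reverses the order and preserves both types and heights.

A \emph{chain of length $p$} is a sequence $z_0<z_1<\dots<z_{p+1}$ whose $p$ consecutive triples are active, have the same type, and have strictly monotone heights. It is a \emph{left chain} if the heights decrease from left to right, and then it \emph{ends} with its rightmost triple. It is a \emph{right chain} if they decrease from right to left, and then it ends with its leftmost triple. A single active triple is a chain of both kinds.

\begin{lemma}\label{lem:chain}
Every chain has length less than $2n$.
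\end{lemma}
\begin{proof}
We may assume that the type is $+$. The $i$-th triple then has $D(\lambda)=\kappa_i(\rho_i-\lambda)$, where $\kappa_i>0$ and the $\rho_i$ are strictly monotone. Let $g=c_0+c_1t+c_2f_0+c_3f_1$ with $(c_2,c_3)\ne(0,0)$. At the $i$-th triple, the slope of $g$ as a function of $t$ changes by
\[
c_2D(0)+c_3D(1)=\kappa_i\big((c_2+c_3)\rho_i-c_3\big).
\]
If $g$ had weakly alternating signs on five terms of the chain, then four slopes of consecutive pairs, and hence three of these changes, would have weakly alternating signs. This is impossible for a nonzero affine function of $\rho_i$.

For $1\le j\le p$, let $g$ define the plane through $z_0$, $z_j$, and $z_{j+1}$. Then $(c_2,c_3)\ne(0,0)$, as the values of $t$ are distinct. Any two further terms occupy positions of opposite parity among these five points. By the previous paragraph, $g$ has the same sign on both. Thus $z_0z_jz_{j+1}$ is a facet of the convex hull of the chain. Symmetrically, so is $z_{j-1}z_jz_{p+1}$. Hence $z_0$ and $z_{p+1}$ have $p$ common neighbors, and Lemma~\ref{lem:common} applies.
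\end{proof}

\subsection{Gates}\label{ssec:gates}

A pair $G=(x,x')$ in $X'$ is a \emph{gate of type $\eta\in\{+,-\}$} for a set $Z\subseteq X'$ if, for every $w\in Z$, we have $x<w<x'$ and the triple $(x,w,x')$ is active of type $\eta$. Write $\rho_G(w)$ and $h_G(w)$ for the root and the height of this triple. Let $\beta_G(w)$ be the slope of the line that contains the triple in the $\rho_G(w)$-view.

By general position, $h_G$ is injective on $Z$. A pair $(y,y')$ in $Z$ is \emph{left} at $G$ if $h_G(y)<h_G(y')$, and \emph{right} at $G$ otherwise. Both relations are transitive.

\begin{lemma}\label{lem:gate}
Let $G=(x,x')$ be a gate for $Z$, and let $(y,y')$ be a pair in $Z$.
\begin{enumerate}
\item[(i)] If the pair is left at $G$, then $(x,y,y')$ is active, has the type of $G$, and has height less than $h_G(y)$. If it is right at $G$, then $(y,y',x')$ is active, has the type of $G$, and has height less than $h_G(y')$.
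\item[(ii)] For both $w=y$ and $w=y'$, the number $\sigma_{yy'}(\rho_G(w))-\beta_G(w)$ is negative if the pair is left at $G$, and positive if it is right at $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the two symmetries, we may assume that $G$ has type $+$ and the pair is left, so $\rho_G(y)<\rho_G(y')$. In the $\rho_G(y)$-view, $y$ lies on the segment $xx'$ and $y'$ lies below it. This gives (ii) for $w=y$. It also shows that $D_{(x,y,y')}$ is negative at $\rho_G(y)$. As this function is positive at $\lambda_y<\rho_G(y)$, we obtain (i). In the $\rho_G(y')$-view, $y'$ lies on the segment $xx'$ and $y$ lies above it, which gives (ii) for $w=y'$.
\end{proof}

Let $G_1,\ldots,G_s$ be gates for $Z$, of types $\eta_1,\ldots,\eta_s$. Let $B_k$ be the set of pairs that are left at $G_k$ if $\eta_k=+$, and the set of pairs that are right at $G_k$ if $\eta_k=-$. The gates are \emph{coherent} on $Z$ if $B_1,\ldots,B_s$, restricted to the pairs in $Z$, are totally ordered by inclusion.

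\begin{lemma}\label{lem:coherent}
If $G_1,\ldots,G_s$ are gates for $Z$, then they are coherent on a subset of $Z$ of size $\Omega(|Z|/s^{10})$.
\end{lemma}
\begin{proof}
For $w\in Z$, abbreviate $\rho_k=\rho_{G_k}(w)$ and $\beta_k=\beta_{G_k}(w)$, and put
\[
\Delta_{kl}(w)=(\rho_k-\rho_l)\alpha_w+(\rho_l-\lambda_w)\beta_k+(\lambda_w-\rho_k)\beta_l .
\]
The quantities $\rho_k-\rho_l$ and $\Delta_{kl}$ are rational functions of bounded degree in the five variables $t(w)$, $f_0(w)$, $f_1(w)$, $\lambda_w$, and $\alpha_w$. Any $q$ real polynomials of bounded degree in five variables realize $O(q^5)$ sign patterns~\cite[Thm.~6.2.1]{Mat02}. So there is a set $Z'\subseteq Z$ of size $\Omega(|Z|/s^{10})$ on which each of these $O(s^2)$ quantities has constant sign (possibly zero).

Let $(y,y')$ be a pair in $Z'$, and let $w\in\{y,y'\}$. Put $e_0=\sigma_{yy'}(\lambda_w)-\alpha_w$ and $e_k=\sigma_{yy'}(\rho_k)-\beta_k$. Since $\sigma_{yy'}$ is affine,
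\begin{equation}\label{eq:three}
(\rho_k-\rho_l)e_0+(\rho_l-\lambda_w)e_k+(\lambda_w-\rho_k)e_l=-\Delta_{kl}(w).
\end{equation}
Suppose that the pair lies in $B_k\setminus B_l$. By Lemma~\ref{lem:gate}(ii), the signs of $e_k$ and $e_l$ are $-\eta_k$ and $\eta_l$, respectively. The signs of $\rho_k-\lambda_w$ and $\rho_l-\lambda_w$ are $\eta_k$ and $\eta_l$. So the second and third terms in~\eqref{eq:three} both have sign $-\eta_k\eta_l$. By~\eqref{eq:tangent}, $e_0$ is positive for $w=y$ and negative for $w=y'$, whereas $\rho_k-\rho_l$ has the same sign at both points. We can therefore choose $w$ so that the first term has sign $-\eta_k\eta_l$ or vanishes. It follows that $\Delta_{kl}$ has sign $\eta_k\eta_l$ on $Z'$.

In the same way, a pair in $B_l\setminus B_k$ forces the opposite sign. Hence one of these two differences contains no pair in $Z'$.
\end{proof}

The next lemma is a simple statement in the spirit of the same-type lemma~\cite{BV98}. We write $W<W'$ if every point of $W$ precedes every point of $W'$.

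\begin{lemma}\label{lem:split}
Let $G_1,\ldots,G_s$ be gates for $W$, where $s<8n^2$ and $|W|\ge32n^4$. Then $W$ has subsets $W_1<\dots<W_n$, each of size at least $|W|/n^{O(1)}$, such that for all $i<j$ and all $k$, the pairs in $W_i\times W_j$ are all left at $G_k$ or all right at $G_k$.
\end{lemma}
\begin{proof}
The functions $t,h_{G_1},\ldots,h_{G_s}$ define at most $8n^2$ linear orders on $W$. Cut each order into $q=32n^4$ intervals of at most $2|W|/q$ points. Each cut is made by a plane: a level set of $t$, or a plane through the two points of a gate. The arrangement of these planes has at most $J=(8n^2q)^3$ cells.

Choose $n$ points of $W$ independently and uniformly at random. The probability that two of them share an interval in some order is at most $8n^2\binom n2\cdot2/q\le1/4$. The probability that one of them lies in a cell with fewer than $|W|/(4nJ)$ points of $W$ is at most $1/4$. Fix a choice for which neither happens, and let the sets $W_i$ be the parts of $W$ in the cells of the chosen points.
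\end{proof}

\subsection{Histories and classes}\label{ssec:classes}

A \emph{history} of length $s$ consists of sets $X'=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_s$, each with at least two points, and of gates $G_k=(x_k,x_k')$ for $k=1,\ldots,s$. The gate $G_k$ has a type $\eta_k$ and a \emph{label} $(p_k,q_k)$ of positive integers. We require the following.
\begin{enumerate}
\item[(H1)] $G_k$ is a gate for $Z_k$, and $G_1,\ldots,G_k$ are coherent on $Z_k$.
\item[(H2)] For every $w\in Z_k$, some left chain of length $p_k$ and some right chain of length $q_k$ end with the triple $(x_k,w,x_k')$.
\item[(H3)] No two gates have both the same type and the same label.
\end{enumerate}
By Lemma~\ref{lem:chain}, we have $p_k,q_k<2n$, so (H3) implies $s<8n^2$. For $0\le j\le s$, let
\[
U_j=\{u_0,v_0\}\cup\{x_k,x_k':k\le j\}.
\]
This set is disjoint from $Z_j$ and has at most $16n^2$ points.

Let $\pi$ be a pair in $Z_j$. Among the gates $G_k$ of type $\eta$ with $k\le j$, let $L^\eta$ be the largest $p_k$ such that $\pi$ is left at $G_k$, and let $R^\eta$ be the largest $q_k$ such that $\pi$ is right at $G_k$. An empty maximum is $0$. The \emph{rank} of $\pi$ at time $j$ is the vector
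\[
\rr_j(\pi)=(L^+,R^-;\ R^+,L^-).
\]
Its \emph{first half} is determined by the sets $B_k$ that contain $\pi$, and its \emph{second half} by those that do not. We compare vectors coordinatewise.

\begin{observation}\label{obs:rank}
The following hold for pairs in $Z_j$.
\begin{enumerate}
\item[(a)] For $j\ge1$, we have $\rr_{j-1}(\pi)\le\rr_j(\pi)$, and the two vectors differ in at most one coordinate.
\item[(b)] Suppose that some $B_k$ with $k\le j$ contains $\pi^*$ but not $\pi$. Then the first half of $\rr_j(\pi)$ is at most that of $\rr_j(\pi^*)$, and the reverse holds for the second halves. In particular, any two ranks at time $j$ have comparable first halves and comparable second halves.
\item[(c)] For every vector $\mm$, the relation $\{\pi:\rr_j(\pi)\ge\mm\}$ is transitive.
\end{enumerate}
\end{observation}
\begin{proof}
Part (a) is immediate. In (b), coherence implies that every $B_l$ with $l\le j$ that contains $\pi$ also contains $\pi^*$. For (c), a positive lower bound on one coordinate describes a union of sets $B_k$, or a union of their complements. By coherence, such a union is empty or equals one of its members, so it is transitive. An intersection of transitive relations is transitive.
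\end{proof}

Let $V_j$ be the set of minimal vectors among the ranks $\rr_j(\pi)$ of the pairs $\pi$ in $Z_j$. A vector $\mm\in V_j$ is \emph{renewed} at time $j$ if $j=0$, or $\mm\notin V_{j-1}$, or some pair $\pi$ in $Z_j$ satisfies $\rr_j(\pi)\ge\mm$ but not $\rr_{j-1}(\pi)\ge\mm$.

Each renewal of a vector $\mm$ at a time $b$ creates a \emph{class} $C=(\mm,b)$. Its members are the pairs $\pi$ in $Z_b$ with $\rr_b(\pi)\ge\mm$. The class is \emph{alive} at time $j\ge b$ if $\mm\in V_b\cap\dots\cap V_j$ and $\mm$ is not renewed at any of the times $b+1,\ldots,j$. Every class is a transitive relation on $Z_b$. Every $\mm\in V_j$ has exactly one class that is alive at time $j$, and this class contains all pairs in $Z_j$ with $\rr_j(\pi)\ge\mm$.

\begin{lemma}\label{lem:classes}
Every history has at most $32n^2$ classes.
\end{lemma}
\begin{proof}
We first count the vectors. Suppose that $\mm\in V_i$ and $\mm'\in V_j$, where $i\le j$, have the same coordinate sum in each half. Take a pair $\pi$ in $Z_j$ with $\rr_j(\pi)=\mm'$. Each half of $\rr_i(\pi)$ is comparable to the corresponding half of $\mm$, and its sum is no larger. Thus $\rr_i(\pi)\le\mm$, and equality holds by minimality. Then $\mm\le\mm'$, so $\mm=\mm'$. Moreover, for $i\le l\le j$ we have $\rr_l(\pi)=\mm$, and $\mm\in V_l$ because ranks never decrease. Both sums lie in $\{0,\ldots,4n-2\}$. Hence at most $16n^2$ vectors occur in the sets $V_j$, each for an interval of times.

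It remains to show that at most two vectors of $V_{j-1}\cap V_j$ are renewed at any time $j\ge1$. Let $\mm$ be such a vector, and let $\pi$ be a pair that causes its renewal. Assume first that $\pi\in B_j$. The coordinate $i$ in which the rank of $\pi$ changes is in the first half. Both $i$ and its new value $a$ depend only on $G_j$, and
\[
\rr_{j-1}(\pi)_i<\mm_i\le a=\rr_j(\pi)_i .
\]
Consider any $\mm'\in V_{j-1}\cap V_j$ with $\mm'_i>\rr_{j-1}(\pi)_i$, and a pair $\pi^*$ in $Z_j$ with $\rr_j(\pi^*)=\mm'$. By minimality, $\rr_{j-1}(\pi^*)=\mm'$ as well. So some $B_k$ with $k<j$ contains $\pi^*$ but not $\pi$. By Observation~\ref{obs:rank}(b), the first half of $\rr_j(\pi)$ is at most that of $\mm'$.

Taking $\mm'=\mm$ shows that $\mm$ and $\rr_j(\pi)$ have the same first half; in particular, $\mm_i=a$. Now let $\mm'\in V_{j-1}\cap V_j$ also be renewed by a pair in $B_j$. Then $\mm'_i=a$, so the first half of $\mm$ is at most that of $\mm'$. By symmetry, these halves are equal. The second halves are comparable and both vectors are minimal, so $\mm=\mm'$.

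The same argument, with the halves exchanged, applies to pairs outside $B_j$. The total number of classes is at most $16n^2+2\cdot8n^2$.
\end{proof}

Put $K=256n^5$. For a class $C=(\mm,b)$, a triple $(x,w,x')$ in $Z_b$ is \emph{$C$-supporting} if $(x,w)$ and $(w,x')$ belong to $C$ and the plane through the triple has all of $U_b$ on one side. Given a history of length $s$, a set $W\subseteq Z_s$ is \emph{saturated} if the following holds for every class $C=(\mm,b)$ alive at time $s$ and all $x,x'\in Z_b$: fewer than $|W|/K^3$ points $w\in W$ make $(x,w,x')$ a $C$-supporting triple.

\begin{lemma}\label{lem:extend}
There is an absolute constant $c$ with the following property. Given a history of length $s$ and a set $W\subseteq Z_s$ with $|W|\ge2n^c$ that is not saturated, the history can be extended by one gate so that $Z_{s+1}\subseteq W$ and $|Z_{s+1}|\ge|W|/n^c$.
\end{lemma}
\begin{proof}
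Let $C=(\mm,b)$, $x$, and $x'$ show that $W$ is not saturated. Every $C$-supporting triple is active, since $u_0,v_0\in U_b$. So there is a set $Z\subseteq W$ of size at least $|W|/(2K^3)$ such that the triples $(x,w,x')$ with $w\in Z$ are $C$-supporting and have the same type $\eta$. Let $G_{s+1}=(x,x')$. Lemma~\ref{lem:coherent} gives a set $Z_{s+1}\subseteq Z$ of size $|W|/n^{O(1)}$ for which (H1) holds. Let $p$ and $q$ be the coordinates $L^\eta$ and $R^\eta$ of $\mm$, and give $G_{s+1}$ the label $(p+1,q+1)$.

To verify (H2), let $w\in Z_{s+1}$ and $T=(x,w,x')$. By symmetry, it suffices to find the left chain. If $p=0$, then $T$ itself will do. Otherwise, as $(x,w)\in C$, this pair is left at some gate $G_k$ of type $\eta$ with $k\le b$ and $p_k\ge p$. Take a left chain of length $p_k$ that ends with $(x_k,x,x_k')$, and replace its last point by $w$. By Lemma~\ref{lem:gate}(i), we obtain a left chain that ends with $T'=(x_k,x,w)$.

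The point $x_k\in U_b$ is on the same side of the plane through $T$ as $u_0$ and $v_0$. In the $\rho(T)$-view, it therefore lies above the line through $x$ and $w$, which means that $D_{T'}(\rho(T))>0$. Since $T$ and $T'$ have the same type, $T$ has smaller height than $T'$. So we can append $x'$ to the chain. Deleting initial points leaves a left chain of length $p+1$ that ends with $T$.

To verify (H3), recall that $C$ is alive at time $s$, so some pair in $Z_s$ has rank exactly $\mm$. This pair is left or right at every gate $G_k$ of type $\eta$ with $k\le s$. Hence $p_k\le p$ or $q_k\le q$, and the label $(p+1,q+1)$ is new for type $\eta$.
\end{proof}

\subsection{Bounding the number of steps}\label{ssec:count}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
Increase the constant $c$ in Lemma~\ref{lem:extend}, if necessary, so that Lemma~\ref{lem:split} also applies to sets of at least $2n^c$ points and loses a factor of at most $n^c$. Suppose, for a contradiction, that $|X'|\ge n^{210cn^2}$.

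We build an $n$-ary tree of depth $200n^2$. Each node consists of a history, say of length $s$, and a saturated set $W\subseteq Z_s$. To \emph{saturate} a set means to apply Lemma~\ref{lem:extend} as long as possible, each time replacing the set by the new last set of the history. The root is obtained by saturating $X'$, starting from the history of length $0$. Given a node with set $W$, we apply Lemma~\ref{lem:split} to $W$ and to the gates of its history. We then saturate each of $W_1,\ldots,W_n$ separately to obtain the children. Along any branch, there are $200n^2$ splits and fewer than $8n^2$ extensions. So all sets have at least $2n^c$ points, and the tree is well defined.

A class is \emph{alive at a node} if it is alive at the last time of that node's history. Let $C=(\mm,b)$ be alive at a node $A$. The history of every descendant extends that of $A$, so the descendants all agree on $Z_b$, on $U_b$, and on the members of $C$. Let $\mu_C(A)$ be the largest $k$ for which there are $k$ nodes in the subtree rooted at $A$ such that $C$ is alive at each of them, and their sets $Y_1<\dots<Y_k$ satisfy $Y_i\times Y_j\subseteq C$ for all $i<j$. The node $A$ itself shows that $\mu_C(A)\ge1$.

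\begin{claim}\label{cl:short}
We have $\mu_C(A)<K$.
\end{claim}

Suppose that $Y_1<\dots<Y_K$ are as in the definition. Choose $y_i\in Y_i$ independently and uniformly at random. Let $i<j<l$, and condition on $y_i$ and $y_l$. Since $Y_j$ is saturated and $C$ is alive at its node, the plane through $y_i,y_j,y_l$ has $U_b$ on one side with probability less than $1/K^3$. So there is a choice for which this happens for no triple. As $K\ge n|U_b|^2$, this contradicts Lemma~\ref{lem:facet}, and Claim~\ref{cl:short} follows.

Define the \emph{potential} of a node by $\Phi(A)=\prod_C\mu_C(A)$, where $C$ ranges over the classes alive at $A$.

\begin{claim}\label{cl:drop}
If all children of a non-leaf node $A$ have the same history as $A$, then one of them has potential at most $\Phi(A)/n$.
\end{claim}

We use a weighted form of Seidenberg's argument; compare~\cite{TWY16}. Let $A_1,\ldots,A_n$ be the children, with sets $W_1<\dots<W_n$. The same classes are alive at all of them and at $A$. Write $i\to_Cj$ if $i<j$ and $W_i\times W_j\subseteq C$. By Lemma~\ref{lem:split}, all pairs in $W_i\times W_j$ have the same rank. So for all $i<j$, some class $C$ alive at $A$ satisfies $i\to_Cj$.

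Let $F_C(j)$ be the maximum of $\mu_C(A_{i_1})+\dots+\mu_C(A_{i_k})$ over all sequences $i_1\to_C\dots\to_Ci_k=j$. Since $C$ is transitive, the corresponding sequences of nodes can be concatenated, and hence $F_C(j)\le\mu_C(A)$. If $i\to_Cj$, then $F_C(i)\le F_C(j)-\mu_C(A_j)$. Consequently, the boxes
\[
\prod_C\big(F_C(j)-\mu_C(A_j),\,F_C(j)\big],\qquad j=1,\ldots,n,
\]
are pairwise disjoint and lie in $\prod_C(0,\mu_C(A)]$. Comparing volumes gives $\sum_j\Phi(A_j)\le\Phi(A)$, which proves Claim~\ref{cl:drop}.

Now walk from the root to a leaf. At each node, move to a child with a longer history if there is one. Otherwise, move to the child given by Claim~\ref{cl:drop}. There are fewer than $8n^2$ steps of the first kind.

Along the walk, the factor $\mu_C$ never increases while $C$ is alive, and removing it when $C$ dies does not increase the potential. Each class enters the potential at most once, with a factor less than $K$ by Claim~\ref{cl:short}. By Lemma~\ref{lem:classes}, applied to the history of the leaf, at most $32n^2$ classes enter. The potential is always at least $1$, and each step of the second kind divides it by at least $n$. Since $K\le n^6$, the number of these steps is at most
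\[
32n^2\,\frac{\log K}{\log n}\le192n^2 .
\]
So the walk has fewer than $200n^2$ steps, a contradiction.
\end{proof}

The vertices of the convex hull of an $n$-free set form an $n$-free set in convex position. Thus Lemma~\ref{lem:convex} and inequality~\eqref{eq:reduce} give the upper bound in Theorem~\ref{thm:main}, and its proof is complete.

\section{Conclusions}\label{sec:con}

We showed that $2^{\Theta(n^2\log n)}$ points in general position in $\RR^3$ are necessary and sufficient to force a cyclic polytope with $n$ vertices. The same bound holds for sets in convex position, and the lower bound holds even for sets that project to a convex polygon. In contrast, a doubly exponential number of points is needed to force a subsequence in which all quadruples have the same orientation.

We made no attempt to optimize the constants, and we do not know whether $\log\cp_3(n)/(n^2\log n)$ converges. The odd dimensions $d\ge5$ remain open, as our proof uses the planarity of the graphs of 3-polytopes. Every facet of an odd-dimensional cyclic polytope still contains one of two distinguished vertices, so most orientations are unconstrained. Is $\cp_d(n)$ bounded by a tower of height $d-1$, with a polynomial in $n$ on top, for every odd $d$?

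\end{document}
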